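# Polylogarithmic convergence of sweeping and pure source transfer methods for Helmholtz equations in heterogeneous media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the moving PML sweeping preconditioner of Engquist and Ying, and a pure source transfer variant of it, solve the finite difference Helmholtz equation in heterogeneous media in a number of iterations polylogarithmic in the wave number $k$. The medium may be any nontrapping medium of Gevrey regularity in dimension $d\ge2$. Rays may turn, form caustics, and touch the layers to any order. Each layer is a single grid line or plane, and the bound is uniform for all mesh sizes between $k^{-3}$ and a fixed fraction of the wavelength. The outer boundary is a sponge layer, and the complex shift and the number of PML points are polylogarithmic in $k$. The proof constructs a norm in phase space in which the error of a sweep is small, including at turning points.

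## 1. Introduction

We study sweeping methods for the Helmholtz equation

$$\Delta u+k^2n(x)u+\mathrm ik\alpha\chi(x)u=-k^2f\qquad\text{in }\mathbb R^d,\quad d\ge2.\tag{1.1}$$

Here $k$ is large and $n$ is the squared refractive index. The function $\chi$ describes a sponge layer of strength $\alpha$ that absorbs outgoing waves. In scattering problems $\chi$ vanishes on the region of interest, so there is no absorption there.

Engquist and Ying [8] proposed to eliminate the unknowns layer by layer and to replace each Schur complement by a local problem with a perfectly matched layer (PML). For variable media they observed iteration counts growing at most logarithmically with the problem size. Their method led to the source transfer method of Chen and Xiang [2], the pure source transfer method of Du and Wu [7], and many related algorithms; see [13, 19, 20] and the survey [10].

The theory has not explained these observations. The convergence proofs in [1, 2, 7] assume a constant medium, and Du and Wu point out that their heterogeneous experiment lies outside their analysis. Special geometries and stratified media are studied in [11, 16]. For general smooth nontrapping media, Galkowski, Gong, Graham, Lafontaine and Spence [9] proved convergence of Schwarz methods with PML. Their result is at the continuous level, and the subdomains, overlaps and PML widths are independent of $k$. The recent analysis of small subdomains in [21] is conditional on stability and contraction assumptions. Sweeping is efficient because its layers are thin, so that their number grows at least like $k$. To our knowledge, no convergence theorem for general media covers this regime.

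We prove such a theorem. Let $\mathcal A$ be the standard $(2d+1)$-point discretization of (1.1). Let $\mathcal N$ be the sweeping preconditioner (Algorithm 1) or the pure source transfer preconditioner (Algorithm 2). For nontrapping Gevrey media, Theorems 4.6 and 5.2 give

$$\|(I-\mathcal A\mathcal N)^\nu\|\le e^{C\alpha}\theta^\nu,\qquad\nu=0,1,2,\dots,\tag{1.2}$$

where $C$ and $\theta<1$ are independent of $k$, the mesh size and the number of layers. One may take $\alpha$ to be a fixed power of $\log k$. Thus GMRES, and even the stationary iteration, reaches a tolerance $\mathrm{tol}$ in $(\log k)^{O(1)}+O(\log(1/\mathrm{tol}))$ steps. The medium need not be close to a constant or stratified one.

Let us explain the difficulty and the idea. Write $P_\alpha$ for the discrete operator with $\chi$ replaced by $1$. A sweep inverts $P_\alpha+E$ exactly, where $E$ is a difference of the half-space Green's operators of two neighbouring layers. These operators have a square root singularity at waves travelling parallel to the layers. As a result $\|E\|\,\|P_\alpha^{-1}\|$ can be of order $k^{1/2}\alpha^{-3/2}$, and a direct perturbation argument fails. Such waves occur whenever a ray turns, and one-way wave equations usually suppress them by damping [18].

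We show that $E$ acts like a Volterra operator along rays. Its strength at a point of phase space is measured by a rate $r$, which is large where the ray is nearly tangent to a layer. The integral of $r$ along a piece of ray is only polylogarithmic in $k$, whatever the order of tangency. A weight that decreases along rays at a large multiple of this rate therefore makes $EP_\alpha^{-1}$ small. The weight must decrease both along the true rays and along the rays of the frozen local problems, and we obtain it by maximizing over paths that switch between the two.

Several tools are classical. Weighted estimates for wave packets go back to [4]; see also [14]. Scales defined by iterated derivatives along a flow are used in subelliptic estimates [12]. Lemma 3.2 uses Pólya's factorization of a differential equation [15]. Assumption (H2) below is the geometric control condition [17], and the discrete PML of Section 5 follows [3, 5, 6].

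Section 2 describes the algorithms and their algebra. Section 3 constructs the weight. Section 4 proves convergence in the whole space. Section 5 treats a bounded grid with finite PMLs and lists the limitations of the result.

We write $\varepsilon=1/k$ and $\ell=\log k$, and assume throughout that $k$ is large. The notation $a\lesssim b$ means $a\le Cb$ with $C$ independent of $k$, the mesh size and $\alpha$. Terms $o(1)$ tend to zero as $k\to\infty$, uniformly in the other parameters.

## 2. Source transfer one grid layer at a time

### 2.1. The discrete problem

Let $h$ be the mesh size and $\kappa=kh$. On $\ell^2(h\mathbb Z^d)$ put $(S_iu)(x)=u(x-he_i)$ and $K_i=\kappa^{-2}(2-S_i-S_i^{-1})$. We sweep in the direction $x_1$, and set $S=S_1$, $K=K_1$ and

$$B=n-\sum_{i\ge2}K_i,\qquad P=K-B,\qquad B_\alpha=B+\mathrm i\varepsilon\alpha,\qquad P_\alpha=K-B_\alpha .$$

The discretization of (1.1) is

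$$\mathcal Au=f,\qquad \mathcal A=P-\mathrm i\varepsilon\alpha\chi.\tag{2.1}$$

The $j$th layer consists of the grid points with $x_1=jh$. The operator $B$ is self-adjoint and block diagonal, with a block $B_j$ on each layer.

We assume that $n$ is real with $\inf n>0$, that $0\le\chi\le1$, and that the following hold.

**(H1)** For some $\gamma\in(0,1)$, each of $V=n,\chi$ has the form $V(x)=\int e^{\mathrm i\omega\cdot x}\,d\hat V(\omega)$ with $\int e^{|\omega|^\gamma}d|\hat V|(\omega)<\infty$.

**(H2)** There are $\tau_0,c_0>0$ such that every ray, that is, every solution of $\dot x=2\xi$, $\dot\xi=\nabla n(x)$ with $|\xi|^2=n(x)$, satisfies $\tau_0^{-1}\int_0^{\tau_0}\chi(x(\tau))\,d\tau\ge2c_0$.

The parameters satisfy

$$k^{-3}\le h\le\kappa_0/k,\qquad \ell^{\,20+1/\gamma}\le\alpha\le k^{\gamma/4}.\tag{2.2}$$

The constant $\kappa_0\le1$ depends only on $n$ and $\chi$ and is fixed in Section 3.2. We require $\kappa_0^2n_*\le2$, where $n_*=1+\sup n$.

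*Remark 2.1.* (i) Assumption (H1) holds for a constant plus a compactly supported Gevrey function of order less than $1/\gamma$. It implies that derivatives of order $i$ are bounded by $C^{i+1}(i!)^{1/\gamma}$.

(ii) If $\chi=1$ outside a compact set, then by compactness (H2) says that no ray stays forever in $\{\chi=0\}$. This holds for every nontrapping medium. If $\chi\equiv1$, there is no condition on the rays.

### 2.2. The algorithms in the whole space

For $\operatorname{Im}\lambda>0$ let $\zeta(\lambda)$ be the root of $\zeta+\zeta^{-1}=2-\lambda$ with $|\zeta|<1$. We recall the Stieltjes transforms of the semicircle and arcsine laws:

$$\zeta=\frac1{2\pi}\int_0^4\frac{\sqrt{t(4-t)}}{t-\lambda}\,dt,\qquad\frac1{\zeta^{-1}-\zeta}=\frac1\pi\int_0^4\frac{dt}{\sqrt{t(4-t)}\,(t-\lambda)}.\tag{2.3}$$

Define the block diagonal operators

$$T=\zeta(\kappa^2B_\alpha),\qquad G=(T^{-1}-T)^{-1}.$$

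Freeze the medium at its values on layer $j$. Then $T_j$ and $G_j$ are the half-space and whole-space Green's operators of $\kappa^2P_\alpha$, restricted to that layer. They are what local problems with a perfect PML on one side, or on both sides, compute. Since $\|T\|<1$, each recursion below has a unique solution in $\ell^2$.

> **Algorithm 1** (source transfer and wave expansion): $u=\mathcal N_1f$.
>
> **Step 1.** For increasing $j$, set $\bar f_j=f_j+T_{j-1}\bar f_{j-1}$.
>
> **Step 2.** For decreasing $j$, set $u_j=T_j(\kappa^2\bar f_j+u_{j+1})$.

> **Algorithm 2** (pure source transfer): $u=\mathcal N_2f$.
>
> **Step 1.** For increasing $j$, set $\bar f_j^+=f_j+T_{j-1}\bar f^+_{j-1}$.
>
> **Step 2.** For decreasing $j$, set $\bar f_j^-=f_j+T_{j+1}\bar f^-_{j+1}$.
>
> **Output.** $u_j=\kappa^2G_j(\bar f_j^++\bar f_j^--f_j)$.

Algorithm 1 is the sweep of [8] with one layer eliminated at a time. In Algorithm 2 the two steps are independent. It is the analogue of the method of [7] for one-line layers, with the transfer performed by $T_j$ rather than by cutoff functions; compare also [13]. In operator form,

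$$\mathcal N_1=\kappa^2(I-TS^{-1})^{-1}T(I-ST)^{-1},\qquad \mathcal N_2=\kappa^2G\big[(I-ST)^{-1}+(I-S^{-1}T)^{-1}-I\big].$$

Let $\top$ denote the transpose without conjugation. The operators $\mathcal A,T,G$ are symmetric, and $S^\top=S^{-1}$. The errors of both algorithms are governed by

$$E^\pm=\kappa^{-2}\big(S^{\pm1}TS^{\mp1}-T\big).$$

**Lemma 2.1.** *The operators $I+E^\pm P_\alpha^{-1}$ are invertible, and*

$$P_\alpha\mathcal N_1=(I+E^+P_\alpha^{-1})^{-1},$$

$$I-P_\alpha\mathcal N_2^\top=\sum_\pm(I+E^\pm P_\alpha^{-1})^{-1}E^\pm P_\alpha^{-1}(T^{-1}-S^{\pm1})G.$$

*Proof.* We have $\kappa^2P_\alpha=T^{-1}+T-S-S^{-1}$. Multiplying out shows that

$$P_\alpha+E^\pm=\kappa^{-2}(I-S^{\pm1}T)\,T^{-1}(I-TS^{\mp1}).$$

This gives the invertibility and the first identity.

Put $v^\pm=\kappa^2(I-TS^{\mp1})^{-1}Gf$. Then $\mathcal N_2^\top f=v^++v^--\kappa^2Gf$ and $(P_\alpha+E^\pm)v^\pm=(T^{-1}-S^{\pm1})Gf$. Therefore

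$$P_\alpha\mathcal N_2^\top f+E^+v^++E^-v^-=(T^{-1}-T)Gf=f.$$

Substituting the expression for $v^\pm$ gives the second identity. ∎

The same formulas define operators on $L^2(\mathbb R^d)$. These are direct integrals of the corresponding operators on the grids $x_0+h\mathbb Z^d$, which depend continuously in norm on $x_0$. Operator bounds on $L^2(\mathbb R^d)$ thus imply the same bounds on $\ell^2(h\mathbb Z^d)$. We work on $L^2(\mathbb R^d)$ until the end of Section 4.

## 3. A weight in phase space

Write $z=(x,\xi)\in\mathbb R^{2d}$ and $H_a=\nabla_\xi a\cdot\nabla_x-\nabla_xa\cdot\nabla_\xi$. With $\sigma(t)=(2/\kappa)\sin(\kappa t/2)$, the symbols of $B$ and $P$ are

$$b=n(x)-\sum_{i\ge2}\sigma(\xi_i)^2,\qquad p=\sigma(\xi_1)^2-b.$$

Fix a Gevrey function $F$ of order $1/\gamma$ with $F(t)=t$ for $t\le n_*$ and $F$ constant for $t\ge n_*+1$. Let $b^\flat,p^\flat$ be obtained by replacing each $\sigma(\xi_i)^2$ by $F(\sigma(\xi_i)^2)$. Put

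$$X=H_{p^\flat},\qquad Y=-H_{b^\flat},\qquad a_0=\arctan\sigma(\xi_1).$$

The field $X$ generates the discrete rays, and $Y$ generates the same motion with $x_1$ frozen. At each point,

$$H_p=X\ \text{ or }\ p\ge1,\qquad\qquad -H_b=Y\ \text{ or }\ b\le-1.\tag{3.1}$$

Moreover $|\nabla p|^2\lesssim1+|p|$, $|\nabla b|^2\lesssim1+|b|$, and

$$X=Y+\vartheta(\xi_1)\,\partial_{x_1},\qquad|\vartheta|\lesssim|a_0|.\tag{3.2}$$

All derivatives of $\sigma$ of positive order are bounded by $1$. Hence $a_0$ and the coefficients of $X$ and $Y$ satisfy the Gevrey bounds of Remark 2.1, uniformly in $\kappa$.

### 3.1. The crossing rate

Let $m=\lceil\ell\rceil$ and $a_j=Y^ja_0$. The function $a_j$ is a sum of at most $(2d)^jj!$ products. Each has $j+1$ factors, which are derivatives of $a_0$ or of coefficients of $Y$, of total order $j$. Thus $|a_j|+|\nabla a_j|\le C^{j+1}((j+1)!)^{1+1/\gamma}$, and so

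$$|a_j|+|\nabla a_j|\lesssim\Lambda^j\quad(0\le j\le m),\qquad\Lambda=C_1\ell^{1+1/\gamma},\tag{3.3}$$

for a suitable $C_1$. Set $\beta=\ell^{13+1/\gamma}$ and $A=\ell^3$. Define

$$r(z)=\min\Big\{r\ge\beta:\ |a_j(z)|\le r^j\big(|a_0(z)|+\sqrt{\varepsilon r}\big)\ \text{ for }1\le j<m\Big\}.\tag{3.4}$$

By (3.3) and $(\Lambda/\beta)^m\le\varepsilon$, the inequality in (3.4) also holds for $j=m$, up to a constant.

**Lemma 3.1.** *The function $r$ is Lipschitz, and almost everywhere*

$$\beta\le r\le\sqrt k/A,\qquad|\nabla r|\lesssim(\varepsilon\beta)^{-1/2}r,\qquad|Xr|+|Yr|\lesssim r^2.$$

*Moreover, $|\partial_1n|+\sqrt\varepsilon\lesssim r\,(|a_0|+\sqrt{\varepsilon r})$.*

*Proof.* By (3.3), $r=C\Lambda k^{1/3}$ satisfies the inequalities in (3.4). This gives the upper bound.

We have $r=\max(\beta,r_1,\dots,r_{m-1})$, where $r_j$ solves $r_j^j(|a_0|+\sqrt{\varepsilon r_j})=|a_j|$. Put $q_0=|a_0|+\sqrt{\varepsilon r}$. Where $r=r_j$, logarithmic differentiation along a vector field $Z$ gives, almost everywhere,

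$$|Z\log r|\le\frac{|Za_j|}{r^jq_0}+\frac{|Za_0|}{q_0}.$$

For a unit vector $Z$, this is $\lesssim1/q_0\le(\varepsilon\beta)^{-1/2}$ by (3.3). For $Z=X$ or $Y$, (3.2) gives $|Za_j|\le|a_{j+1}|+C\Lambda^j|a_0|\lesssim r^{j+1}q_0$, and $|Za_0|=|a_1|\le rq_0$.

Finally, $a_1=\sigma'(\xi_1)\,\partial_1n/(1+\sigma(\xi_1)^2)$. If $|\sigma(\xi_1)|\le1$, then $\sigma'(\xi_1)^2\ge3/4$. Otherwise $|a_0|\ge\pi/4$. In both cases $|\partial_1n|\lesssim|a_1|+|a_0|\lesssim rq_0$. Also $\sqrt\varepsilon\le q_0$. ∎

A *broken trajectory* is a continuous path made of finitely many arcs, each a forward integral curve of $X$ or of $Y$. Although $r$ may be as large as $k^{1/3}$, its integral along such paths is small.

**Lemma 3.2.** *Along every broken trajectory $z(\tau)$ of duration at most $1/\beta$, we have $\int r(z(\tau))\,d\tau\le C_2\ell^3$.*

*Proof.* Start the trajectory at $\tau=0$. Put $v_j=\Lambda^{-j}a_j(z(\tau))$ and $v=(v_0,\dots,v_{m-1})^\top$. By (3.2) and (3.3),

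$$v'=\Xi(\tau)v+\Lambda v_me_{m-1},\qquad|v_j|\lesssim1\quad(0\le j\le m).$$

The matrix $\Xi$ has entries $\Lambda$ on the first superdiagonal, bounded entries in the first column, and zeros elsewhere. We first reduce this system to bidiagonal form.

Let $\Psi'=\Xi\Psi$ with $\Psi(0)=I$. In the Frobenius norm, $\|\Psi-I\|_F\lesssim\Lambda\sqrt m/\beta=o(1)$. Hence $\Psi=LU$, with $L$ lower triangular and $U$ upper triangular with unit diagonal. Both factors are Lipschitz in $\tau$. The matrices $L-I$ and $U-I$ have disjoint supports, and

$$(L-I)+(U-I)=\Psi-I-(L-I)(U-I).$$

Continuity from $\tau=0$ therefore gives $\|L-I\|_F=o(1)$.

Differentiating $\Psi=LU$ yields

$$L^{-1}\Xi L-L^{-1}L'=U'U^{-1}.$$

The right side is strictly upper triangular, and the left side vanishes above the first superdiagonal. So only that superdiagonal remains. Consequently $y=L^{-1}v$ satisfies

$$y_j'=\Lambda g_jy_{j+1}\quad(j\le m-2),\qquad|y'_{m-1}|\lesssim\Lambda,$$

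where $g_j=L_{j+1,j+1}/L_{jj}\in[\frac12,2]$ is continuous.

Let $\bar y$ solve the same system with the same initial value, but with $\bar y_{m-1}'=0$. Then $|y_j-\bar y_j|\lesssim(2\Lambda/\beta)^{m-j}\le e^{j-m}$. Put $\psi_j=|\bar y_j|+e^{j-m}$. We have

$$|y_j|\lesssim\psi_j\lesssim\sqrt m,\qquad\psi_0\lesssim|a_0|+\varepsilon.$$

By Rolle's theorem, each $\bar y_j$ vanishes identically or has fewer than $m$ zeros. So each $\bar y_j$ has at most $m$ intervals of monotonicity. On each of them the integral of $|\bar y_j'|/\psi_j$ is $\lesssim m$. It follows that $\int\Lambda\psi_{j+1}/\psi_j\,d\tau\lesssim m^2$. Therefore

$$\bar r:=\beta+\Lambda\sum_{j=0}^{m-2}\frac{\psi_{j+1}}{\psi_j}\qquad\text{satisfies}\qquad\int\bar r\,d\tau\lesssim m^3.$$

Since $\Lambda^i\psi_i\le\bar r^{\,i}\psi_0$ and $\bar r\ge2\Lambda$, the relation $v=Ly$ gives

$$|a_j|\lesssim\sum_{i\le j}\Lambda^{j-i}\bar r^{\,i}\psi_0\lesssim\bar r^{\,j}(|a_0|+\varepsilon).$$

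By (3.4), $r\lesssim\bar r$ along the trajectory. ∎

### 3.2. Construction of the weight

**Lemma 3.3.** *There is a Lipschitz function $\varphi$ such that, almost everywhere,*

$$0\le\varphi\lesssim\ell^3,\qquad|\nabla\varphi|\lesssim\ell^3(\varepsilon\beta)^{-1/2},\qquad X\varphi,\ Y\varphi\ \ge\ r-C_2\ell^3\beta.$$

*Proof.* Define

$$\varphi(z)=\sup\int_{-\tau}^0\big(r(z(t))-C_2\ell^3\beta\big)\,dt,$$

where the supremum is over all $\tau\ge0$ and all broken trajectories with $z(0)=z$. By Lemma 3.2, a piece of duration $1/\beta$ makes a nonpositive contribution. We may therefore restrict to $\tau\le1/\beta$, and then $0\le\varphi\le C_2\ell^3$.

For a fixed schedule of switches between $X$ and $Y$, the map $z\mapsto z(t)$ has Lipschitz constant at most $2$. By Lemmas 3.1 and 3.2, the integral is a Lipschitz function of $z$ with constant $\lesssim\ell^3(\varepsilon\beta)^{-1/2}$. The supremum has the same property. Appending a short arc of $X$ or $Y$ to a trajectory proves the last inequalities wherever $\varphi$ is differentiable. ∎

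Next we use (H2). Let $\Phi_\tau$ be the flow of $X$, and set

$$\bar\chi=\frac1{\tau_0}\int_0^{\tau_0}\chi\circ\Phi_\tau\,d\tau,\qquad g=\int_0^{\tau_0}\Big(1-\frac\tau{\tau_0}\Big)\chi\circ\Phi_\tau\,d\tau.$$

These functions and their gradients are uniformly bounded. Integration by parts gives $Xg=\bar\chi-\chi$.

Modulo the period $2\pi/\kappa$ in each $\xi_i$, the set $\{|p|\le\delta\}$ lies within distance $C(\delta+\kappa^2)$ of $\{|\xi|^2=n\}$, for small $\delta$ and $\kappa$. On bounded sets of $\xi$, we have $\sigma(\xi_i)^2\to\xi_i^2$ in $C^2$ as $\kappa\to0$. By (H2) and Gronwall's inequality, we can fix $\delta,\kappa_0>0$ such that

$$\bar\chi\ge c_0\quad\text{on }\{|p|\le\delta\}\qquad\text{for all }\kappa\le\kappa_0.\tag{3.5}$$

Fix $c_1\in(0,\frac12]$ with $c_1|Yg|\le\frac12$, and define

$$w=e^{-A\varphi-c_1\alpha g},\qquad\rho=A\varepsilon r,\qquad q=\big(\sigma(\xi_1)^2+\rho\big)^{1/2},\qquad D=\varepsilon\alpha\big(1+c_1(\bar\chi-\chi)\big).$$

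Then $\frac12\varepsilon\alpha\le D\le\frac32\varepsilon\alpha$ and $A\beta\varepsilon\le\rho\le\sqrt\varepsilon$. By (2.2) and the choice of $\beta$, we have $A\ell^3\beta=o(\alpha)$ and $A\ell^3=o(\sqrt\beta)$. Lemmas 3.1 and 3.3 now give

$$|\log w|\lesssim\alpha,\qquad|\nabla\log w|\le\sqrt k,\tag{3.6}$$

$$\varepsilon\alpha-\varepsilon X\log w\ge\rho+D-o(\varepsilon\alpha),\qquad\varepsilon\alpha-\varepsilon Y\log w\ge\rho+\tfrac12\varepsilon\alpha-o(\varepsilon\alpha),\tag{3.7}$$

$$\varepsilon\big(|\partial_1n|+\sqrt\varepsilon\big)\lesssim A^{-1}\rho q.\tag{3.8}$$

We call a positive Lipschitz function $\eta$ *admissible* if

$$|\log\eta|\lesssim\ell,\qquad|\nabla\log\eta|\lesssim\sqrt k,\qquad|X\log\eta|+|Y\log\eta|\lesssim r.$$

The functions $\rho$, $D$ and $q$ are admissible by Lemma 3.1. For $q$ we use $|X\sigma(\xi_1)|=|Y\sigma(\xi_1)|\le|\partial_1n|\lesssim rq$. Admissibility is preserved by sums, products and fixed powers. It is also preserved, uniformly, by adding a constant in $[0,4\kappa^{-2}]$.

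## 4. Convergence in the whole space

### 4.1. Wave packets

The transform

$$\tilde u(x,\xi)=(2\pi\varepsilon)^{-d/2}(\pi\varepsilon)^{-d/4}\int u(y)\,e^{-\mathrm i\xi\cdot(y-x)/\varepsilon-|y-x|^2/(2\varepsilon)}\,dy$$

is an isometry from $L^2(\mathbb R^d)$ into $L^2(\mathbb R^{2d})$. For admissible $\eta$ we use the norms

$$\|u\|_\eta=\|w\eta\,\tilde u\|_{L^2},\qquad\|u\|_*=\|w\tilde u\|_{L^2}.$$

We also write $\|\cdot\|_*$ for the induced operator norm. For fixed parameters, all these norms are equivalent to the $L^2$ norm.

**Lemma 4.1.** *Let $W>0$ satisfy $|\log W|\lesssim\alpha$ and $|\nabla\log W|\lesssim\sqrt k$. Let*

$$Q=c+V(x)+\sum_i(c_i^+S_i+c_i^-S_i^{-1}),$$

*where $c$ and $c_i^\pm$ are constants, $|c_i^\pm|\lesssim\kappa^{-2}$, and $\int(1+|\omega|^2)e^{|\omega|^\gamma/2}d|\hat V|\lesssim1$. Let $a$ be the symbol obtained by replacing $S_i$ by $e^{-\mathrm i\kappa\xi_i}$.*

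(i) *We have* $\ \|W(\widetilde{Qu}-a\tilde u)\|_{L^2}\lesssim\|W(\sqrt\varepsilon|\nabla a|+\varepsilon)\tilde u\|_{L^2}$.

(ii) *If $a$ is real, then*

$$\operatorname{Im}\int W^2\,\widetilde{Qu}\,\overline{\tilde u}=\varepsilon\int W^2(H_a\log W)|\tilde u|^2+O(\varepsilon)\|W\tilde u\|_{L^2}^2.$$

*Proof.* Let $\mathcal D_x=\nabla_x-\mathrm i\xi/\varepsilon$ and $\mathcal D_\xi=\nabla_\xi$. Applying $j\le2$ of these operators to $\tilde u$ multiplies the Gaussian window by $k^{j/2}$ times a polynomial in $(y-x)/\sqrt\varepsilon$. By the inversion formula, the result is an integral operator applied to $\tilde u$, with kernel $\lesssim k^{j/2}\varepsilon^{-d}e^{-|z-z'|^2/(5\varepsilon)}$. Since $W(z)/W(z')\le e^{C|z-z'|/\sqrt\varepsilon}$, Young's inequality gives

$$\|W\mathcal D^j\tilde u\|_{L^2}\lesssim k^{j/2}\|W\tilde u\|_{L^2}.\tag{4.1}$$

The transforms of $S_i^{\pm1}u$ and of $e^{\mathrm i\omega\cdot y}u$ are $\tilde u(x\mp he_i,\xi)$ and $e^{\mathrm i\omega\cdot x}\tilde u(x,\xi-\varepsilon\omega)$. Taylor's formula gives

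$$\tilde u(x-he_i,\xi)=e^{-\mathrm i\kappa\xi_i}(\tilde u-h\mathcal D_{x_i}\tilde u)+h^2\int_0^1(1-t)e^{-\mathrm i\kappa\xi_i(1-t)}(\mathcal D_{x_i}^2\tilde u)(x-the_i,\xi)\,dt.$$

We expand $\tilde u(x+he_i,\xi)$ and $\tilde u(x,\xi-\varepsilon\omega)$ in the same way.

A translation of length at most $h$ changes $W$ by a bounded factor. A translation of length at most $\varepsilon|\omega|$ changes it by at most

$$e^{C\min(\sqrt\varepsilon|\omega|,\,\alpha)}\le e^{C(\sqrt\varepsilon|\omega|)^\gamma\alpha^{1-\gamma}}\le e^{|\omega|^\gamma/2},$$

by (2.2). Summing the expansions and using (4.1) and $\kappa^{-2}h^2=\varepsilon^2$, we obtain

$$\widetilde{Qu}=a\tilde u-\mathrm i\varepsilon(\nabla_\xi a\cdot\mathcal D_x-\nabla_xa\cdot\mathcal D_\xi)\tilde u+e_u,\qquad\|We_u\|_{L^2}\lesssim\varepsilon\|W\tilde u\|_{L^2}.$$

The second derivatives of $a$ are bounded, so (4.1) also holds for the weight $W(\sqrt\varepsilon|\nabla a|+\varepsilon)$. This proves (i).

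For (ii), note that $2\operatorname{Re}(\overline{\tilde u}\,\mathcal D\tilde u)=\nabla|\tilde u|^2$. The middle term therefore contributes $-\frac\varepsilon2\int W^2H_a|\tilde u|^2$. Integrate by parts, using that $H_a$ is divergence free. ∎

Let $\delta^\pm=n(\cdot\mp he_1)-n$ and $\partial^\pm=\kappa^{-1}(I-S^{\pm1})$. Then $S^{\pm1}BS^{\mp1}=B+\delta^\pm$, and

$$[B,\partial^\pm]=\kappa^{-1}\delta^\pm S^{\pm1},\qquad[K,B]=\kappa^{-1}(\delta^+\partial^++\delta^-\partial^-)-\kappa^{-2}(\delta^++\delta^-).$$

Lemma 4.1 applies to $V=h^{-1}\delta^\pm=\mp\partial_1n+O(h)$ and to $V=h^{-2}(\delta^++\delta^-)$. It also applies to $\partial^\pm$, whose symbol has modulus $|\sigma(\xi_1)|$. With (3.8), we find for admissible $\eta$ that

$$\|S^{\pm1}u\|_\eta\lesssim\|u\|_\eta,\qquad\|\partial^\pm u\|_\eta\lesssim\|u\|_{\eta q},\qquad\kappa^{-1}\|\delta^\pm u\|_\eta\lesssim A^{-1}\|u\|_{\eta\rho q},\tag{4.2}$$

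$$\|[K,B]u\|_\eta\lesssim A^{-1}\|u\|_{\eta\rho q^2}.\tag{4.3}$$

### 4.2. Weighted resolvent estimates

Let $\Gamma$ be the polygonal path from $0$ through $(2-2\mathrm i)\kappa^{-2}$ to $4\kappa^{-2}$. For $s\in\Gamma$ write

$$\mu=|s|,\qquad Q_s=B_\alpha-s,\qquad R_s=Q_s^{-1}.$$

Since $b\le2\kappa^{-2}$, the symbol of $Q_s$ has modulus $\gtrsim|b|+\mu$. Lemma 4.1(i), the bounds on $\nabla p$ and $\nabla b$, and $\varepsilon\alpha\le\sqrt\varepsilon$ give, for admissible $\eta$,

$$\|w\eta\,p\,\tilde u\|_{L^2}\lesssim\|P_\alpha u\|_\eta+\sqrt\varepsilon\|u\|_\eta,\qquad\|w\eta(|b|+\mu)\tilde u\|_{L^2}\lesssim\|Q_su\|_\eta+\sqrt\varepsilon\|u\|_\eta.\tag{4.4}$$

All estimates below are uniform in $s\in\Gamma$.

**Lemma 4.2.** *For admissible $\eta$,*

$$\|u\|_{\eta(\rho+D)}\le(1+o(1))\|P_\alpha u\|_\eta,\qquad\|u\|_{\eta(\rho+\mu)}\lesssim\|Q_su\|_\eta.$$

*Proof.* Take $W=w\eta(\rho+D)^{1/2}$. By Lemma 4.1(ii),

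$$-\operatorname{Im}\int W^2\,\widetilde{P_\alpha u}\,\overline{\tilde u}=\int W^2\big(\varepsilon\alpha-\varepsilon H_p\log W+O(\varepsilon)\big)|\tilde u|^2.$$

Where $H_p=X$, the bracket is at least $(1-o(1))(\rho+D)$. This follows from (3.7), because the admissible factors of $W$ contribute only $O(\varepsilon r)=o(\rho)$.

Elsewhere $p\ge1$ by (3.1). There $\varepsilon|H_p\log W|\lesssim\sqrt\varepsilon|\nabla p|$ and $\rho+D\lesssim\sqrt\varepsilon$, so the bracket is at least $\rho+D-C\sqrt\varepsilon\,p^2$. Consequently

$$(1-o(1))\|u\|^2_{\eta(\rho+D)}\le\|P_\alpha u\|_\eta\|u\|_{\eta(\rho+D)}+C\sqrt\varepsilon\,\|Wp\tilde u\|_{L^2}^2.$$

By (4.4) and $\varepsilon\le\rho+D\lesssim1$, the last term is $o(1)\big(\|P_\alpha u\|_\eta^2+\|u\|_{\eta(\rho+D)}^2\big)$. This proves the first estimate.

For $\mu\ge1$, the second estimate follows from (4.4). For $\mu\le1$ we have $-\operatorname{Im}s=\mu/\sqrt2$. With $W=w\eta(\rho+\mu+\varepsilon\alpha)^{1/2}$,

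$$\operatorname{Im}\int W^2\,\widetilde{Q_su}\,\overline{\tilde u}=\int W^2\big(\varepsilon\alpha+\mu/\sqrt2+\varepsilon H_b\log W+O(\varepsilon)\big)|\tilde u|^2.$$

By (3.1) and (3.7), the bracket is at least $c(\rho+\mu+\varepsilon\alpha)-C\sqrt\varepsilon\,b^2$ for some $c>0$. We conclude as before, using the second estimate in (4.4). ∎

A wave can be close to the characteristic sets of both $P$ and $B$ only if it is nearly parallel to the layers. The next lemma makes this quantitative.

**Lemma 4.3.** *For admissible $\eta$,*

$$\|v\|_{\eta(q^2+\mu)}\lesssim\|Q_sv\|_\eta+\|P_\alpha Q_sv\|_{\eta/(\rho+\mu)},\tag{4.5}$$

$$\|v\|_{\eta(q^2+\mu)}\lesssim\|P_\alpha v\|_\eta+\|Q_sP_\alpha v\|_{\eta/\rho}.\tag{4.6}$$

*Proof.* Since $K=P_\alpha+Q_s+s$, Lemma 4.2 gives

$$\|Kv\|_\eta+\|v\|_{\eta(\rho+\mu)}\lesssim\|P_\alpha v\|_\eta+\|Q_sv\|_\eta.$$

The symbol $\sigma(\xi_1)^2$ of $K$ has gradient at most $2q$, and $\sqrt\varepsilon\,q+\varepsilon=o(q^2)$. Lemma 4.1(i) therefore yields

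$$\|v\|_{\eta(q^2+\mu)}\lesssim\|P_\alpha v\|_\eta+\|Q_sv\|_\eta.\tag{4.7}$$

Now $P_\alpha Q_s-Q_sP_\alpha=[K,B]$. By Lemma 4.2 and (4.3),

$$\|P_\alpha v\|_\eta\lesssim\|Q_sP_\alpha v\|_{\eta/(\rho+\mu)}\lesssim\|P_\alpha Q_sv\|_{\eta/(\rho+\mu)}+A^{-1}\|v\|_{\eta q^2},$$

$$\|Q_sv\|_\eta\lesssim\|P_\alpha Q_sv\|_{\eta/\rho}\lesssim\|Q_sP_\alpha v\|_{\eta/\rho}+A^{-1}\|v\|_{\eta q^2}.$$

Insert either bound into (4.7). The last term is absorbed because $A\to\infty$. ∎

### 4.3. The errors of the source transfers

Deforming the contours in (2.3) into the lower half-plane gives

$$T=-\frac\kappa{2\pi}\int_\Gamma\sqrt{s(4-\kappa^2s)}\,R_s\,ds,\qquad G=-\frac1{\pi\kappa}\int_\Gamma\frac{R_s\,ds}{\sqrt{s(4-\kappa^2s)}}.\tag{4.8}$$

Put $R_s^\pm=S^{\pm1}R_sS^{\mp1}$. The resolvent identity gives

$$E^\pm=\frac1{2\pi\kappa}\int_\Gamma\sqrt{s(4-\kappa^2s)}\;R_s^\pm\delta^\pm R_s\,ds.\tag{4.9}$$

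**Lemma 4.4.** *We have*

$$\|E^\pm u\|_*\lesssim\frac\ell A\big(\|u\|_\rho+\|P_\alpha u\|_{\sqrt\rho/q}\big)\lesssim\frac\ell A\|P_\alpha u\|_*.$$

*Proof.* Let $\eta=\rho q/\big((\rho+\mu)(q^2+\mu)\big)$. By Lemma 4.2, (4.2), and (4.5) with $v=R_su$,

$$\kappa^{-1}\|R_s^\pm\delta^\pm R_su\|_*\lesssim A^{-1}\|R_su\|_{\rho q/(\rho+\mu)}\lesssim A^{-1}\big(\|u\|_\eta+\|P_\alpha u\|_{\eta/(\rho+\mu)}\big).$$

Using $\sqrt\mu\,q\le q^2+\mu$, $\sqrt{\mu\rho}\le\rho+\mu$ and $\rho\ge\varepsilon$, we have pointwise

$$\sqrt\mu\,\eta\le\frac\rho{\mu+\varepsilon},\qquad\frac{\sqrt\mu\,\eta}{\rho+\mu}\le\frac{\sqrt\rho/q}{\mu+\varepsilon}.$$

By (2.2), $\int_\Gamma(\mu+\varepsilon)^{-1}|ds|\lesssim\ell$. So (4.9) gives the first inequality. The second follows from Lemma 4.2 and $\sqrt\rho\le q$. ∎

**Lemma 4.5.** *We have* $\ \|P_\alpha\mathcal N_1-I\|_*+\|P_\alpha\mathcal N_2^\top-I\|_*\lesssim1/\ell$.

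*Proof.* Lemma 4.4 gives $\|E^\pm P_\alpha^{-1}\|_*\lesssim\ell^{-2}$. By Lemma 2.1, this proves the bound for $\mathcal N_1$. For $\mathcal N_2^\top$ it remains to estimate $E^\pm P_\alpha^{-1}$ applied to

$$(T^{-1}-S^{\pm1})G=(I+T)^{-1}+\kappa\,\partial^\pm G.$$

By (4.8) and Lemma 4.2, $\|T\|_*\lesssim\kappa\int_\Gamma\mu^{-1/2}|ds|\lesssim1$. The identity $(1+\zeta)^{-1}=1+(1+\zeta)/(\lambda-4)$ gives

$$(I+T)^{-1}=I+\kappa^{-2}R_{4\kappa^{-2}}(I+T),$$

so $\|(I+T)^{-1}\|_*\lesssim1$. The first term therefore contributes $O(\ell^{-2})$.

For the second term, put $v_s=P_\alpha^{-1}\partial^\pm R_sf$. Then

$$P_\alpha v_s=\partial^\pm R_sf,\qquad Q_sP_\alpha v_s=\partial^\pm f+\kappa^{-1}\delta^\pm S^{\pm1}R_sf.$$

Apply (4.6) with $\eta=\rho/(q^2+\mu)$, and then (4.2) and Lemma 4.2. This gives

$$\|v_s\|_\rho\lesssim\|R_sf\|_{\eta q}+\|f\|_{\eta q/\rho}\lesssim\|f\|_{q/(q^2+\mu)}\le(\mu+\varepsilon)^{-1/2}\|f\|_*.$$

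Similarly,

$$\|P_\alpha v_s\|_{\sqrt\rho/q}\lesssim\|R_sf\|_{\sqrt\rho}\lesssim(\mu+\varepsilon)^{-1/2}\|f\|_*.$$

By the first inequality of Lemma 4.4 and by (4.8),

$$\|E^\pm P_\alpha^{-1}\kappa\,\partial^\pm G\|_*\lesssim\frac\ell A\int_\Gamma\frac{|ds|}{|s(4-\kappa^2s)|^{1/2}(\mu+\varepsilon)^{1/2}}\lesssim\frac{\ell^2}A=\frac1\ell.\qquad∎$$

We can now prove the main result.

**Theorem 4.6.** *Assume (H1) and (H2). There are $\kappa_0,k_0,C>0$ and $\theta\in(0,1)$, depending only on $d$, $\gamma$, $n$ and $\chi$, with the following property. If $k\ge k_0$ and (2.2) holds, then $\mathcal A$ is invertible on $\ell^2(h\mathbb Z^d)$. Moreover, for $i=1,2$ and all $\nu\ge0$,*

$$\|(I-\mathcal A\mathcal N_i)^\nu\|\le e^{C\alpha}\theta^\nu,\qquad\|(I-\mathcal N_i\mathcal A)^\nu\|\le e^{C\alpha}\theta^\nu.$$

*Proof.* Write $\mathcal A=(I+\Theta)P_\alpha$ with $\Theta=\mathrm i\varepsilon\alpha(1-\chi)P_\alpha^{-1}$. Put $\theta_0=(1+c_0c_1)^{-1}$.

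On $\{|p|\le\delta\}$, (3.5) gives

$$\frac D{\varepsilon\alpha}\ge1-\chi+c_0c_1\ge\frac{1-\chi}{\theta_0}.$$

Elsewhere $1-\chi\le|p|/\delta$. By Lemma 4.1(i), (4.4) and Lemma 4.2,

$$\|\varepsilon\alpha(1-\chi)u\|_*\le\theta_0\|u\|_D+C\varepsilon\alpha\big(\|P_\alpha u\|_*+\sqrt\varepsilon\|u\|_*\big)\le(\theta_0+o(1))\|P_\alpha u\|_*.$$

Thus $\|\Theta\|_*\le\theta_0+o(1)$. In particular $\mathcal A$ is invertible, with $\|\mathcal A^{-1}\|_*\lesssim(\varepsilon\alpha)^{-1}$.

For $\mathcal N=\mathcal N_1$ or $\mathcal N=\mathcal N_2^\top$, we have

$$I-\mathcal A\mathcal N=(I-P_\alpha\mathcal N)-\Theta P_\alpha\mathcal N.$$

Lemma 4.5 shows that $\|I-\mathcal A\mathcal N\|_*\le\theta:=(1+\theta_0)/2$ for large $k$. By (3.6), the norms $\|\cdot\|_*$ and $\|\cdot\|_{L^2}$ differ by a factor of at most $e^{C\alpha}$. Hence, in $L^2$,

$$\|(I-\mathcal A\mathcal N)^\nu\|\le e^{C\alpha}\theta^\nu,\qquad\|\mathcal A\|+\|\mathcal A^{-1}\|\le e^{C\alpha}.$$

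Transposition turns the bound for $I-\mathcal A\mathcal N_2^\top$ into the bound for $I-\mathcal N_2\mathcal A$. The remaining bounds follow by conjugation with $\mathcal A$, after enlarging $C$. Finally, we pass to $\ell^2(h\mathbb Z^d)$ as explained at the end of Section 2. ∎

*Remark 4.1.* (i) The GMRES residual is no larger than that of the stationary iteration. Both methods therefore need $O(\alpha+\log(1/\mathrm{tol}))$ steps, and one may take $\alpha=(\log k)^{20+1/\gamma}$. We have not tried to optimize this exponent.

(ii) The theorem covers the Gaussian lens $n=c^{-2}$, $c=\frac43-\frac23e^{-20|x|^2}$, of [7, Example 4.2]. This medium satisfies (H1), and it is nontrapping because $|x|/c$ has positive radial derivative.

## 5. The algorithms for the truncated problem

We now pass to a finite linear system and to local problems of finite size. Let $h=1/N$. Suppose that $n-1$ and $\chi-1$ are Gevrey functions of order less than $1/\gamma$ with compact support in $(0,1)^d$. Suppose also that no ray stays forever in $\{\chi=0\}$. We keep the layers $j=0,\dots,N$ and impose zero Dirichlet conditions at $x_i=0,1$ for $i\ge2$. The blocks $B_j,T_j,G_j$ are now finite matrices.

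### 5.1. The moving PML

Fix a layer $j$ and put $\lambda=\kappa^2(B_j+\mathrm i\varepsilon\alpha)$. An *element* of complex length $L$ couples two consecutive layers through the block matrix

$$\frac{1-\lambda/4}L\begin{pmatrix}1&-1\\-1&1\end{pmatrix}-\frac{L\lambda}4\begin{pmatrix}1&1\\1&1\end{pmatrix}.\tag{5.1}$$

Assembling elements with $L=1$ gives the scheme $\kappa^2P_\alpha$ in the frozen medium.

Our PML is a chain of elements ending with a zero Dirichlet value. It uses each of the lengths

$$L=e^{\mathrm i\pi/4}2^i,\qquad i\in\mathbb Z,\quad|i|\le2\log_2(1/h),$$

exactly $\nu_0$ times. It thus has $J\lesssim\nu_0\ell$ layers.

Let $\hat T_j$ map a source on layer $j$ to the solution on that layer, when the PML is attached on one side and a unit element ending with a zero value is attached on the other. Define $\hat G_j$ in the same way with the PML on both sides.

**Lemma 5.1.** *For large $\nu_0$ these local problems are uniquely solvable, and*

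$$\|\hat T_j-T_j\|+\|\hat G_j-G_j\|\lesssim h^{-1}e^{-\nu_0}.$$

*Proof.* Diagonalizing $B_j$, we may take $\lambda$ to be a scalar. Put

$$Z=\tfrac12(\zeta^{-1}-\zeta),\qquad y=\frac Z{1-\lambda/4}=2\,\frac{1-\zeta}{1+\zeta}.$$

Then $Z^2=-\lambda(1-\lambda/4)$, so $|Z|$ and $|y|$ lie between constant multiples of $h$ and of $1$. Also $-\pi/2<\arg y<0$, because $|\zeta|<1$ and $\operatorname{Im}\zeta>0$.

The diagonal and off-diagonal entries $d_L$ and $o_L$ of (5.1) satisfy

$$d_L^2-o_L^2=Z^2,\qquad d_L\pm Z=\frac{1-\lambda/4}L\Big(1\pm\frac{Ly}2\Big)^2.$$

Eliminating the PML from its far end gives Schur complements $Z_1=d_{L_1}$ and $Z_i=d_{L_i}-o_{L_i}^2/(d_{L_i}+Z_{i-1})$. By induction,

$$\frac{Z_i-Z}{Z_i+Z}=\prod_{i'\le i}\Big(\frac{1-L_{i'}y/2}{1+L_{i'}y/2}\Big)^2.$$

Every factor has modulus less than $1$, since $|\arg(Ly)|<\pi/4$. In particular $d_L/Z$ and $Z_i/Z$ have positive real parts, so no pivot vanishes.

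At least $\nu_0$ of the lengths satisfy $1\le|Ly|/2\le2$, and each of these contributes a factor of modulus less than $1/e$. Hence $|Z_J-Z|\lesssim e^{-\nu_0}|Z|$. The lemma follows from

$$\hat T_j=(\zeta^{-1}+Z_J-Z)^{-1},\qquad\hat G_j=(2Z_J)^{-1},\qquad G_j=(2Z)^{-1}.\qquad∎$$

### 5.2. Convergence on the bounded grid

Let $\hat{\mathcal A}$ be the matrix of (2.1) on the layers $0,\dots,N$, closed by the PML conditions $u_{-1}=\hat T_0u_0$ and $u_{N+1}=\hat T_Nu_N$.

Let $\hat{\mathcal N}_1$ and $\hat{\mathcal N}_2$ be Algorithms 1 and 2 on these layers, with $\hat T_j,\hat G_j$ in place of $T_j,G_j$. The transfers start from $\bar f_0=\bar f_0^+=f_0$ and $\bar f_N^-=f_N$. Step 2 of Algorithm 1 starts from $u_N=\kappa^2\hat G_N\bar f_N$.

**Theorem 5.2.** *Under the assumptions of this section, there are $\kappa_0,k_0,C,C_3>0$ and $\theta_1\in(0,1)$ with the following property. If $k\ge k_0$, (2.2) holds and $\nu_0=\lceil C_3\alpha\rceil$, then $\hat{\mathcal A}$ is invertible and*

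$$\|(I-\hat{\mathcal A}\hat{\mathcal N}_i)^\nu\|\le e^{C\alpha}\theta_1^\nu,\qquad i=1,2,\quad\nu\ge0.$$

*In particular, for $\alpha=(\log k)^{20+1/\gamma}$, the PML has $O((\log k)^{21+1/\gamma})$ layers. Right-preconditioned GMRES then reduces any residual by the factor $\mathrm{tol}$ in*

$$O\big((\log k)^{20+1/\gamma}+\log(1/\mathrm{tol})\big)$$

*iterations, uniformly in the number of layers.*

*Proof.* Extend $n$ and $\chi$ evenly and $2$-periodically in $x_2,\dots,x_d$. The extensions satisfy (H1). They satisfy (H2) by compactness, since a ray cannot leave a cell without meeting $\{\chi=1\}$.

The Floquet–Bloch decomposition in these variables has norm-continuous fibres. The bounds of Theorem 4.6 therefore hold on periodic grid functions, and in particular on the odd ones. This is the Dirichlet problem on the infinite strip.

Let $f$ be supported in the layers $0,\dots,N$. The medium is constant in the layers $j\le0$ and $j\ge N$. Summing the recursions there shows that the output of either algorithm satisfies

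$$u_{j-1}=T_0u_j\quad(j\le0),\qquad u_{j+1}=T_Nu_j\quad(j\ge N).$$

For Algorithm 1 it also gives $u_N=\kappa^2G_N\bar f_N$. Since $\chi=1$ in these layers, the residual $f-\mathcal Au$ is again supported in the layers $0,\dots,N$.

Let $\mathcal E$ be the restriction of $I-\mathcal A\mathcal N_i$ to such functions. We have shown that $\mathcal E$ is the finite iteration matrix formed with the exact $T_j$ and $G_j$, and that $\|\mathcal E^\nu\|\le e^{C\alpha}\theta^\nu$.

Put $\hat{\mathcal E}=I-\hat{\mathcal A}\hat{\mathcal N}_i$. We have $\|T_j\|<1$ and $\|G_j\|\lesssim h^{-1}$. For large $C_3$, Lemma 5.1 gives $\|\hat T_j\|\le1+h$. Each sweep has at most $N+1$ steps, so $\|\hat{\mathcal E}-\mathcal E\|\lesssim h^{-C}e^{-\nu_0}$.

The norm $\sup_\nu\theta^{-\nu}\|\mathcal E^\nu v\|$ lies between $\|v\|$ and $e^{C\alpha}\|v\|$, and $\mathcal E$ has norm at most $\theta$ in it. Consequently

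$$\|\hat{\mathcal E}^\nu\|\le e^{C\alpha}\big(\theta+e^{C\alpha}\|\hat{\mathcal E}-\mathcal E\|\big)^\nu.$$

Since $\log(1/h)\le3\ell\lesssim\alpha$, a large $C_3$ makes the bracket at most $\theta_1=(1+\theta)/2$. Finally, $\hat{\mathcal E}^\nu\to0$ implies that $\hat{\mathcal A}$ is invertible. ∎

*Remark 5.1.* (i) For $d=2$ the local problems are banded, with bandwidth $O(J)$. Their factorizations cost $O(J^3N^2)$ operations in total, and one iteration costs $O(J^2N^2)$. The stationary iteration thus solves the system with $O(N^2)$ unknowns in $N^2(\log k)^{O(1)}(1+\log(1/\mathrm{tol}))$ operations, in exact arithmetic.

(ii) Our parameters differ from those tested in [8]. There the shift and the PML size are fixed, and several layers are eliminated at once. Here the shift and the PML size are polylogarithmic, the PML is graded and uses the frozen medium, and one layer is eliminated at a time. The outer absorption is provided by a sponge layer. We do not prove a bounded iteration count, and we do not treat discontinuous media.

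(iii) The theorems concern the solution of the discrete system. We do not estimate the discretization or sponge truncation errors. The range (2.2) includes both a fixed number of points per wavelength and the finer meshes used to control pollution.
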